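\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.0in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm*}{Theorem}
\newtheorem*{introqi}{Theorem \ref{thm:qi}}
\newtheorem*{intromain}{Theorem \ref{thm:main}}
\newtheorem*{introsemi}{Corollary \ref{cor:semi}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\bd}{bd}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\begin{abstract}
Let $G$ be a one-ended finitely presented group of type $FP_3^{\Z_2}$ with no splitting over a two-ended subgroup. Suppose $G$ splits over a virtually $\Z^2$ subgroup that is at most polynomially distorted. We show that, apart from the virtually polycyclic and Seifert exceptions, every group quasi-isometric to $G$ splits over a virtually $\Z^2$ subgroup. If the given splitting is not crossed by a second coarsely separating $\Z^2$, then every quasi-isometry carries it to a splitting. Nothing is assumed about the vertex groups, the topology at infinity or the number of complementary components. This answers Papasoglu's question on splittings over $\Z^2$ for a class that contains all CAT(0) and biautomatic groups.
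\end{abstract}
\title{Quasi-Isometry Invariance of Group Splittings over $\Z^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A group \emph{splits} over a subgroup $H$ if it is a non-trivial amalgam or an HNN extension over $H$. It is a basic problem to decide which splittings are visible in the large-scale geometry of a group. Stallings' theorem \cite{Sta} shows that splittings over finite subgroups are. The two-ended case was settled by Bowditch \cite{Bow} for hyperbolic groups and by Papasoglu for finitely presented groups.

\begin{thm*}[\cite{Pap05}]
Among one-ended finitely presented groups that are not virtually surface groups, splitting over a two-ended subgroup is invariant under quasi-isometry.
\end{thm*}

The next case is $\Z^2$, which includes the torus decomposition of a $3$-manifold. Its algebraic theory is well developed \cite{DSa,DSw,SS}. Papasoglu asked whether splittings over $\Z^2$, or over $\Z^n$, are invariant under quasi-isometry; see the problem list \cite{Kap}, and \cite{BeGT} for a recent variant. Positive answers are known for $3$-manifold groups \cite{KL,Rie} and for many graphs of coarse Poincar\'e duality groups \cite{MSW,Pap07}. Our starting point is the work of Margolis, which in rank two gives the following.

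\begin{thm*}[\cite{Mar}]
Suppose $G$ has type $FP_3^{\Z_2}$ and is $1$-acyclic at infinity over $\Z_2$. Let $H\leq G$ be virtually $\Z^2$, and suppose some neighbourhood of $H$ has three deep complementary components. Then every quasi-isometry $G\to\Gamma$ takes $H$ to within finite Hausdorff distance of a subgroup over which $\Gamma$ splits.
\end{thm*}

Both geometric hypotheses are restrictive. Acyclicity at infinity fails for every group of cohomological dimension two. So does the weaker hypothesis of essential components used in \cite{Mar}, which forces $H^3(G,\Z_2G)\neq0$. The hypothesis of three components fails for tori in closed aspherical $3$-manifolds. We remove both hypotheses, at the price of a bound on distortion.

We say that $H$ has \emph{polynomial growth in $G$} if the number of elements of $H$ in the ball of radius $R$ in $G$ is bounded by a polynomial in $R$. For a virtually $\Z^2$ subgroup, this holds whenever $H$ is undistorted or polynomially distorted.

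\begin{introqi}
Let $G$ be a one-ended finitely presented group of type $FP_3^{\Z_2}$ that is not virtually polycyclic and does not split over a two-ended subgroup. Suppose $G$ splits over a virtually $\Z^2$ subgroup of polynomial growth in $G$. If $\Gamma$ is quasi-isometric to $G$, then either $\Gamma$ splits over a virtually $\Z^2$ subgroup, or $\Gamma$ has a two-ended normal subgroup with Fuchsian quotient.
\end{introqi}

The second alternative is needed for the product of $\Z$ with a hyperbolic triangle group. Under non-positive curvature, the hypotheses on finiteness and growth hold automatically.

\begin{introsemi}
Let $G$ be a one-ended semihyperbolic group, for instance a CAT(0) or biautomatic group, that splits over a virtually $\Z^2$ subgroup but not over a two-ended subgroup. Then every group quasi-isometric to $G$ has a finite index subgroup that splits over a virtually $\Z^2$ subgroup.
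\end{introsemi}

An individual splitting need not be preserved: a quasi-isometry of $\mathbb H^2\times\R$ can take a periodic vertical plane to one that is not periodic. Our main theorem says that this can only happen when the edge group is crossed by a second torus, as it is in that example. We say that a subgroup $J$ \emph{crosses} $H$ if there is a set $U$, whose boundary lies in a bounded neighbourhood of $J$, such that both $H\cap U$ and $H\setminus U$ contain points arbitrarily far from $J$.

\begin{intromain}
Let $G$ be a group of type $FP_3^{\Z_2}$ that is not virtually polycyclic. Suppose $G$ splits over a virtually $\Z^2$ subgroup $H_0$ of polynomial growth in $G$, and no infinite index subgroup of $H_0$ coarsely separates $G$. Then one of the following holds.
\begin{enumerate}
\item For every quasi-isometry $f:G\to\Gamma$, the set $f(H_0)$ is at finite Hausdorff distance from a subgroup over which $\Gamma$ splits.
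\item Some element $l\in H_0$ and some element acting hyperbolically on the Bass--Serre tree generate a subgroup $J\cong\Z^2$ that crosses $H_0$. For every quasi-isometry $f:G\to\Gamma$, the group $\Gamma$ is coarsely separated by a subgroup isomorphic to $\Z^2$, which contains a cyclic subgroup at finite Hausdorff distance from $f(\langle l\rangle)$.
\end{enumerate}
\end{intromain}

In particular, (1) holds if the splitting is acylindrical. These results do not settle Papasoglu's question in full. We use type $FP_3^{\Z_2}$ and polynomial growth in an essential way, and the counting arguments of Section \ref{sec:insep} are particular to rank two.

To outline the proof, call the image of $H_0$ under a quasi-isometry a \emph{wall}. The hypotheses of \cite{Mar} prevent walls from crossing. We allow them to cross and analyse the result. The existence of a crossing forces a Morse property for walls, whether or not the components are essential. Since walls are planes, this property leads to a pair of walls whose translation groups play ping-pong. We obtain many disjoint parallel copies of the intersection of these two walls, too many for a set of polynomial growth to cut them all. It follows that all walls connected by crossings share a direction, and the Bass--Serre tree shows that this direction is a cyclic subgroup.

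Several ingredients come from earlier work. The cohomology class of a wall and the study of its stabiliser are adapted from \cite{Mar}, where the latter is credited to Kleiner. The treatment of three-sided walls follows Vavrichek \cite{Vav}, and classes of walls connected by crossings appear in \cite{DSw,SS}. Our planar counting is in the spirit of Burton and Keane \cite{BK}, Lemma \ref{lem:commens} is a variant of the Choquet--Deny argument, and the invariant measure in Section \ref{sec:final} is built as in Plante \cite{Pla}.

Section \ref{sec:prelim} introduces walls, and Section \ref{sec:morse} proves the Morse property. In Section \ref{sec:insep} we find the common direction, and in Section \ref{sec:crossed} we use it to construct the subgroups in case (2). Section \ref{sec:final} treats uncrossed walls and proves the results stated above.

\section{Coarse Geometric Preliminaries}\label{sec:prelim}

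Finitely generated groups carry word metrics, and $N_r(Y)$ is the closed $r$-neighbourhood of $Y$. We write $Y\preceq Z$, and say $Z$ \emph{coarsely contains} $Y$, if $Y\subseteq N_r(Z)$ for some $r$. Two sets are \emph{parallel} if each coarsely contains the other. A coset $gK$ is parallel to $gKg^{-1}$, and for subgroups $K,K'$ we have $N_r(K)\cap N_r(K')\preceq K\cap K'$ \cite[Lemma 2.2]{MSW}. We write $\bd U$ for the set of endpoints of edges of the Cayley graph that join $U$ to its complement $U^c$. A subgroup $K$ \emph{coarsely separates} if there is a set $U$ with $\bd U\preceq K$, $U\not\preceq K$ and $U^c\not\preceq K$.

\emph{Until Section \ref{sec:apps}, $G$ and $H_0$ satisfy the hypotheses of Theorem \ref{thm:main}}, and $\Gamma$ is a finitely generated group quasi-isometric to $G$. Fix a finite index subgroup $H\cong\Z^2$ of $H_0$, and an integer $\nu\geq1$ such that $|H\cap N_R(1)|=O(R^\nu)$. We include a basis of $H$ among the generators of $G$, so that $H$ is the vertex set of a square grid in the Cayley graph. A \emph{ray} or \emph{line} is a simple infinite or bi-infinite edge path in this grid.

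Let $T$ be the Bass--Serre tree, $e$ an edge with stabiliser $H_0$, and $v$ a vertex. Choose a component $T^+$ of $T\setminus e$ and put $A=\{g\in G\mid gv\in T^+\}$. Then $HA=A$ and $\bd A$ is parallel to $H$. We note that
\begin{equation}\label{eq:ascend}
\text{if $K\leq H_0$, $t\in G$ and $t^{-1}Kt\leq K$, then $t^{-1}Kt=K$.}
\end{equation}
Indeed, if $a\in K\setminus t^{-1}Kt$, the products $\prod_{j=0}^{k-1}t^{-j}a^{\epsilon_j}t^j$ with $\epsilon_j\in\{0,1\}$ are $2^k$ distinct elements of $K$ of length $O(k)$. So the splitting is not a strictly ascending HNN extension. As $G$ is not virtually polycyclic, $T$ is not a line. Hence $G$ contains a non-abelian free group, and $G$ and $\Gamma$ are non-amenable.

\subsection{Cuts}
A set $U\subseteq\Gamma$ is a \emph{$C$-cut} if $|\bd U\cap N_R(x)|\leq CR^\nu$ for all $x$ and all $R\geq1$. A point $x$ is \emph{$D$-deep} in $U$ if $N_D(x)\subseteq U$, and a path is $D$-deep if its vertices are. We call $U$ \emph{deep} if it has $D$-deep points for every $D$, and \emph{shallow} otherwise.

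Cuts form a Boolean algebra. A shallow cut has uniformly polynomial growth, whereas $\Gamma$ has exponential growth, so the shallow cuts form an ideal. We write $U\leq V$ if $U\setminus V$ is shallow. We call $U$ and $V$ \emph{equivalent} if $U\leq V\leq U$, and write $U<V$ if $U\leq V$ and they are not equivalent.

\begin{lem}\label{lem:trap}
For every $C$ there is a $D$ such that every $C$-cut with a $D$-deep point is deep.
\end{lem}
\begin{proof}
Let $(x_n)$ be the simple random walk started at a $D$-deep point of $U$. By Kesten's theorem \cite{Kes}, there is a $\rho<1$ with $\mathbb P(x_n=y)\leq\rho^n$ for all $y$. The probability that the walk ever meets $\bd U$ is at most $\sum_{n\geq D}Cn^\nu\rho^n$, which is less than $1/2$ for large $D$. For each fixed $D'$, the probability that $x_n\in N_{D'}(\bd U)$ tends to zero. Hence $U$ has a $D'$-deep point.
\end{proof}

\subsection{Walls}
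A \emph{chart} is a quasi-isometry $\phi:G\to\Gamma$ with a chosen coarse inverse $\bar\phi$. It acts on cuts by $\phi U:=\bar\phi^{-1}(U)$. We call $W=\phi(H)$ a \emph{wall}, $\phi A$ and $\phi A^c$ its \emph{half-spaces}, and the maps $\phi h\bar\phi$ with $h\in H$ its \emph{translations}. A wall always comes with a chart, through which statements about $H$ transfer to it.

A \emph{uniform family} consists of all charts satisfying given bounds on the quasi-isometry constants, and a constant is \emph{uniform} if it depends only on these bounds. The translations of $W$ have uniform constants, and preserve $W$ and its half-spaces up to uniformly bounded error. Since $H$ is abelian, \emph{each translation of $W$ moves the points of $N_r(W)$ a bounded distance}.

A \emph{side} of $W$ is a set $U$ such that $\bd U\preceq W$ and both $U$ and $U^c$ are deep. We say $H$ is \emph{two-sided} if each of its sides is equivalent to $A$ or $A^c$. Otherwise it has three disjoint sides.

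\begin{lem}\label{lem:sides}\leavevmode
\begin{enumerate}
\item If $U$ is deep and $\bd U\preceq W$, then for every $D$ the set of $D$-deep points of $U$ coarsely contains $W$. There are countably many such $U$ up to equivalence.
\item If $W_1\preceq W_2$ are walls, then they are parallel.
\item Suppose $H$ is two-sided. For every $D$ there is a $D'$ such that any two $D'$-deep points $x,y$ of $A$ are joined by a $D$-deep path. Its length is bounded in terms of $D$, $d(x,y)$ and $d(x,H)$. The same holds for $A^c$.
\item Given $C$ and a uniform family, there is a $c$ with the following property. If $U$ is a $C$-cut, $A_1$ is a half-space in the family and $U\leq A_1$, then for all $D$, every $(D+c)$-deep point of $U$ is $D$-deep in $A_1$.
\end{enumerate}
\end{lem}
\begin{proof}
Take any $r$ with $\bd A\subseteq N_r(H)$. There are finitely many $H$-orbits of components of $G\setminus N_r(H)$, and the stabiliser of a component acts cocompactly on its boundary. The stabiliser of a deep component therefore coarsely separates $G$, so it has finite index in $H$. Thus there are finitely many deep components, each invariant under a finite index subgroup, and the remaining components lie in a single bounded neighbourhood of $H$. Letting $r$ vary gives (1) and (3).

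For (2), both half-spaces of $W_1$ coarsely contain $W_2$ by (1), so $W_2\preceq W_1$. For (4), Lemma \ref{lem:trap} gives a $D_0$ such that $U\cap A_1^c$ has no $D_0$-deep point. Every point of $A_1^c$ is within a uniform distance of a $D_0$-deep point of $A_1^c$, so it cannot be very deep in $U$.
\end{proof}

A set $U$ \emph{divides} a wall if the wall contains points arbitrarily deep in $U$ and points arbitrarily deep in $U^c$. The \emph{corners} of $U$ and $V$ are $U\cap V$, $U\cap V^c$, $U^c\cap V$ and $U^c\cap V^c$.

\begin{lem}\label{lem:cross}
Let $A_1,A_2$ be sides of walls $W_1,W_2$. Then $A_2$ divides $W_1$ if and only if all four corners are deep and the walls are not parallel.
\end{lem}
\begin{proof}
The forward implication follows from Lemma \ref{lem:sides}(1). Conversely, suppose the corners are deep but $W_1$ has no very deep points in, say, $A_2$. Then $W_2$ coarsely contains the boundaries of $A_1\cap A_2$ and $A_1^c\cap A_2$. Both of these corners therefore coarsely contain $W_2$. Hence $W_2\preceq W_1$ and the walls are parallel.
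\end{proof}

When these conditions hold, we say the walls \emph{cross}. By the lemma, this relation is symmetric and independent of the choice of sides. If $H$ is two-sided, half-spaces of non-crossing walls always have a shallow corner. In particular, they are comparable under $\leq$ as soon as $A_1\cap A_2$ and $A_1^c\cap A_2^c$ are deep.

\begin{lem}\label{lem:nonamen}
Suppose $H\leq S\leq G$ and $S$ coarsely contains a wall that crosses $H$. Then $S$ is non-amenable and contains a hyperbolic element $t$ whose axis contains $e$.
\end{lem}
\begin{proof}
The group $S$ has arbitrarily deep points in every side of $H$. Applied to $A$ and $A^c$, this shows that $e$ lies between two of its $S$-translates. Two of these three edges are coherently oriented, which gives $t$.

If $S$ is amenable, it preserves the axis of $t$ or fixes one of its ends. In the second case, \eqref{eq:ascend} applied to $S\cap H_0$ shows that all edges of the axis have the same stabiliser in $S$. So in either case $S$ preserves the axis and normalises $S\cap H_0$. Since $T$ is not a line, a half-tree branches off the axis between $e$ and $te$. Thus $A\triangle tA$ is a side of $H$. It meets only finitely many cosets of $S\cap H_0$ in $S$, so $S$ has no very deep points in it. This is a contradiction.
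\end{proof}

\subsection{Asymptotic Walls}
The model for the next lemma is a pair of vertical planes in $\mathbb H^2\times\R$ over geodesics with a common endpoint.

\begin{lem}\label{lem:asymp}
Given a uniform family of walls in $G$ and $r\geq0$, there is an $m$ with the following property. Suppose $W'$ is in the family, $N_r(W')$ contains a ball of radius $m$ of the grid $H$, and $W'$ neither crosses nor is parallel to $H$. Then $H$ is two-sided.

Suppose also that $W'$ crosses no wall $hW'$ with $h\in H$. Then, after possibly exchanging $A$ and $A^c$, there are a half-space $A'<A$ of $W'$ and a non-zero homomorphism $\chi:H\to\R$ such that:
\begin{enumerate}
\item $hA'<A'$ whenever $\chi(h)>0$, and the half-plane $\{\chi>0\}$ is coarsely contained in $W'$;
\item for a uniform $c$ and every $R$, the sets $A$ and $A'$ agree on $N_R(x)\setminus N_c(H)$ whenever $x\in H$ and $\chi(x)$ is large enough.
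\end{enumerate}
\end{lem}
\begin{proof}
Consider walls $W_k=\phi_k(H)$ in the family such that $N_r(W_k)$ contains the ball of radius $k$ about $1$ in $H$. After precomposing with elements of $H$ and passing to a subsequence, the charts $\phi_k$ converge pointwise to a chart $\phi$. Then $H\preceq\phi(H)$, so these walls are parallel.

Suppose $H$ has disjoint sides $E_1,E_2,E_3$ and no $W_k$ crosses $H$. For large $k$, each $\phi_kE_i\cap\phi E_i$ is deep by Lemma \ref{lem:trap}. The wall $W_k$ has arbitrarily deep points in at most one of the sides $\phi E_i$ of $H$. For the other two indices, $\bd(\phi_kE_i\cap\phi E_i)\preceq H$, so $H\preceq\phi_kE_i$. Since two disjoint sides of $W_k$ coarsely contain $H$, the walls $W_k$ and $H$ are parallel. This proves the first assertion.

If $H$ is two-sided, $\phi A$ is equivalent to $A$ or $A^c$. Lemma \ref{lem:sides}(4) then gives a uniform $c$ for which the following holds.
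\begin{itemize}
\item[$(*)$] For all $r$ and $R$, if $N_r(W')$ contains a large enough ball of $H$ about $x$, then a half-space of $W'$ agrees with $A$ on $N_R(x)\setminus N_c(H)$.
\end{itemize}
Call this half-space $A'$, and let $a,b$ be a basis of $H$. If $m$ is large, Lemma \ref{lem:trap} shows that $A\cap A'\cap aA'\cap bA'$ is deep, as is the intersection of the four complements. So $A'$ is comparable with $A$, $aA'$ and $bA'$. Passing to complements and inverses if necessary, we may assume $A'<A$, $aA'\leq A'$ and $bA'\leq A'$.

Let $h\in H$. For large $k$, both $A'$ and $hA'$ lie between $(ab)^kA'$ and $A$, so they are comparable. Thus the semigroup $\Sigma=\{h\mid hA'\leq A'\}$ satisfies $\Sigma\cup\Sigma^{-1}=H$. If $g$ is very deep in $A'$ and $g'$ is very deep in $A^c$, then $hg\in A'$ and $hg'\notin A'$ for every $h\in\Sigma$. Hence $\Sigma\preceq W'$, and so $\Sigma\neq H$. A semigroup with these properties satisfies $\{\chi>0\}\subseteq\Sigma\subseteq\{\chi\geq0\}$ for some $\chi\neq0$. This proves (1). Part (2) follows from (1), $(*)$ and $A'\leq A$.
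\end{proof}

\section{A Morse Property for Walls}\label{sec:morse}

\emph{Throughout Sections \ref{sec:morse}--\ref{sec:crossed}, we assume that some wall in $G$ crosses $H$.}

\subsection{The Class of a Wall}
All coefficients are in $\Z_2$. Extend the chain complex of the Cayley graph to a partial resolution $C_3\to C_2\to C_1\to C_0$ by finitely generated free $\Z_2G$-modules. We call the elements of the standard $\Z_2$-bases \emph{cells}, and regard each cell as located at a point of $G$. In this section cochains have finite support. A cochain is \emph{closed on $Y$} if its coboundary vanishes on the cells located in $Y$.

Tile $\R^2$ by the squares of the grid, indexed by $H$ through their lower left corners. For a wall $W=\phi(H)$ in $G$, the usual induction on dimension \cite{KK,Mar} gives:
\begin{itemize}
\item a chain map $\iota:C_\bullet(\R^2)\to C_\bullet$ over $\phi$;
\item a chain map $\pi:C_\bullet\to C_\bullet(\R^2)$ over a closest point projection to $W$;
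\item a homotopy $\Phi$ with $\partial\Phi+\Phi\partial=1+\iota\pi$ in degrees at most two.
\end{itemize}
On cells within distance $u$ of $W$, these maps have displacement at most $F(u)$, for a uniform increasing function $F$ with $F(u)\geq u$. Let $[W]=\iota[\R^2]$. This is a locally finite $2$-cycle with $\pi[W]=[\R^2]$. For $W=H$ we choose $\iota$ to be $H$-equivariant and to be the inclusion on the grid. For general $W$ we compose this map with a chain map $\phi_\#:C_\bullet\to C_\bullet$ over $\phi$, so that $[W]=\phi_\#[H]$.

Pull back the indicator function of one square by $\pi$ and restrict it to a neighbourhood of $W$. For any $r$, this gives a $2$-cochain $\alpha$ that is closed on $N_r(W)$ and has $\alpha[W]=1$. Its support lies within a bounded distance, depending on $r$, of any prescribed point of $W$.

\begin{lem}\label{lem:restrict}
For every $r$ there is an $r'$ with the following property. If a $2$-cochain $\tau$ is closed on $N_{r'}(W)$ and $\tau[W]=0$, then $\tau+\delta\eta$ vanishes on $N_r(W)$ for some $1$-cochain $\eta$.
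\end{lem}
\begin{proof}
We have $\tau\iota=\delta\eta_0$ for a finitely supported cochain $\eta_0$ on $\R^2$. If $r'$ is large, then on $N_r(W)$ we have $\tau=\tau\iota\pi+\tau\Phi\partial=\delta(\eta_0\pi+\tau\Phi)$. Let $\eta$ be the restriction of $\eta_0\pi+\tau\Phi$ to a slightly larger neighbourhood of $W$.
\end{proof}

Let $A_W$ be a half-space of $W$. In the situation of the lemma, with $r$ large, $1_{A_W}\delta\tau=\delta\big(1_{A_W}(\tau+\delta\eta)\big)$. Hence there are an $r_0$ and a class $\omega(W)$ of $3$-cochains modulo coboundaries such that
\begin{equation}\label{eq:omega}
[1_{A_W}\delta\tau]=\tau[W]\cdot\omega(W)\qquad\text{whenever $\tau$ is closed on $N_{r_0}(W)$.}
\end{equation}
Taking $\tau=\alpha$, we see that $\omega(W)$ has a representative within a bounded distance of each point of $W$. The class $\omega(H)$ is $H$-invariant. It is the class that \cite{Mar} obtains from the coarse Mayer--Vietoris sequence. There it must be non-zero, but the following conclusion holds in either case.

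\begin{prop}\label{prop:morse}
For every $C$ there is a $D$ such that no finite $2$-cycle $\sigma$ agrees with $[H]$ on $N_D(1)$ and satisfies $|\supp\sigma\cap N_R(1)|\leq CR^{\nu+1}$ for all $R\geq1$.
\end{prop}
\begin{proof}
Let $W'=\phi(H)$ cross $H$, with half-space $A'$ and projection $\pi'$. The maps $\iota,\pi,\Phi$ are those of $H$.

\emph{Case 1: $\omega(H)=0$.} Finite $2$-cycles are boundaries, so it suffices to find a finitely supported cocycle that is non-zero on $[H]$.

Put $Q=1_A[W']$. Its boundary lies near both walls. Choose a locally finite $2$-chain $P$ in $\R^2$ with $\partial P=\pi\partial Q$, and form the locally finite cycle
$$\xi=Q+\Phi\partial Q+\iota P.$$
It agrees with $Q$ outside $N_r(H)$, for a uniform $r$ that we take to be large. We claim that $P$ takes both values at points arbitrarily far from $W'$. If not, then after adding $[\R^2]$ to $P$ if necessary, $\xi$ is supported near $W'$. The locally finite $2$-cycle $\pi'\xi$ in $\R^2$ then has value $1$ at points very deep in $A$ and value $0$ at points very deep in $A^c$. Such a cycle is constant, and $A$ divides $W'$, so this is impossible.

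Let $r'\geq r_0$ be given by Lemma \ref{lem:restrict}, and take $\alpha$ closed on $N_{r'}(H)$ with $\alpha[H]=1$. By assumption, $1_A\delta\alpha=\delta\beta$ for some $\beta$. Then $\beta$ is closed on $A^c\cup N_{r'}(H)$ and $\alpha+\beta$ is closed on $A\cup N_{r'}(H)$. One of them is non-zero on $[H]$. Since the previous paragraph applies equally to $A^c$, we may assume that $\alpha$ itself is closed on $A\cup N_{r'}(H)$.

Choose $h_1,h_2\in H$, far from $W'$, with $P(h_1)\neq P(h_2)$. Near $h_i$ we have $\xi=P(h_i)[H]$. So $\tau=h_1\alpha+h_2\alpha$ satisfies $\tau(\xi)=1$ and $\tau[H]=0$. Choose $\tau'=\tau+\delta\eta$ vanishing on $N_r(H)$. Then $\zeta=1_A\tau'$ is a cocycle, and
$$\zeta[W']=\tau'(Q)=\tau'(\xi)=1.$$
The required cocycle is $\zeta\phi_\#$.

\emph{Case 2: $\omega:=\omega(H)\neq0$.} Since $A'$ divides $H$, the class $\omega$ has representatives $\omega_1$ and $\omega_2$ supported very deep in $A'$ and $A'^c$ respectively. Writing $\omega_1+\omega_2=\delta\tau$, we get $\omega=\tau[W']\,\omega(W')$ from \eqref{eq:omega}. Hence $\omega=\omega(W')$. The classes $x^{-1}\omega$ with $x\in W'$ thus have representatives in one fixed ball, so there are finitely many of them. This means that the stabiliser $S$ of $\omega$ coarsely contains $W'$. By Lemma \ref{lem:nonamen}, $S$ has a finitely generated non-amenable subgroup $S_0$ containing a hyperbolic element $t$ whose axis contains $e$. Fix a representative $\omega_0$ of $\omega$, and for each generator $a$ of $S_0$ choose $\tau_a$ with $\delta\tau_a=\omega_0+a\omega_0$.

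Suppose $\sigma$ is as in the statement, and write $\sigma=\partial b$. Define a finitely supported function on $S_0$ by $u(s)=(s\omega_0)(b)$. Since $u(s)+u(sa)=(s\tau_a)(\sigma)$, this function can change only within a fixed distance $r$ of $\supp\sigma$.

The points $t^{\pm k}$ lie in different half-spaces of $H$, at distance comparable to $k$ from both $1$ and $H$. If $D$ is large compared with $k$, the simple random walk on $S_0$ from either point meets $N_r(\supp\sigma)$ with probability at most
$$\sum_{n\geq \epsilon k}C'(n+k)^{\nu+1}\rho^n,$$
where $\epsilon>0$, $\rho<1$ and $C'$ do not depend on $k$ or $\sigma$. Fix $k$ so large that this is less than $1$. The walk is transient, so $u(t^k)=u(t^{-k})=0$.

On the other hand, choose $\tau$ with $\delta\tau=t^k\omega_0+t^{-k}\omega_0$. For $k$ large, \eqref{eq:omega} gives $\omega=\tau[H]\,\omega$, so $\tau[H]=1$. If $N_D(1)$ contains the support of $\tau$, then $u(t^k)+u(t^{-k})=\tau(\sigma)=1$. This is a contradiction.
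\end{proof}

\subsection{Polygons of Walls}
We apply Proposition \ref{prop:morse} to cycles assembled from pieces of walls. The extra power of $R$ allows the pieces to fit less and less well as we move away from the base point.

\begin{lem}\label{lem:polygon}
Given a uniform family and $r\geq0$, there are a $D$ and an unbounded non-decreasing function $\lambda\geq r$ with the following property. Let $W_0,\dots,W_k$ be walls in the family, where $k\leq4$ and $W_0=W_k=H$. Let $x\in H$ be at distance at least $D$ from $W_1,\dots,W_{k-1}$, and put
$$Y_i=\{y\mid d(y,W_i)\leq\lambda(d(x,y))\}.$$
Suppose $z_1,\dots,z_k$ are finite $1$-chains with a common boundary, $z_i$ lies in $Y_{i-1}\cap Y_i$, and $z_1+z_k=\partial P$ for a finite set $P$ of squares. Then $x\notin P$.
\end{lem}
\begin{proof}
Choose $\lambda$ to grow so slowly that $F(\lambda(R))\leq F(r)+R/4$ and $|N_{2F(\lambda(R))}(1)|=O(R+1)$. For $0<i<k$, let $\iota_i,\pi_i,\Phi_i$ be the maps associated to $W_i$. The cycle $u_i=z_i+z_{i+1}$ lies in $Y_i$. It bounds $\sigma_i=\Phi_iu_i+\iota_iP_i$, where $P_i$ is the finite $2$-chain with $\partial P_i=\pi_iu_i$. Thus $\sigma=\iota_0P+\sum_i\sigma_i$ is a finite $2$-cycle.

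A cell of $\sigma_i$ in $N_R(x)$ is within $2F(\lambda(2R+2F(r)))$ of $W_i$. Hence $|\supp\sigma\cap N_R(x)|\leq CR^{\nu+1}$, where $C$ depends only on $r$ and the family. If $D$ is large, the chains $\sigma_i$ and $\partial P$ avoid $N_{D/4}(x)$. So if $x\in P$, then $\sigma$ agrees with $[H]$ on a ball about $x$ whose radius tends to infinity with $D$. This contradicts Proposition \ref{prop:morse}.
\end{proof}

\begin{cor}\label{cor:corridor}
Given a uniform family and $r\geq0$, there are a $D$ and an unbounded non-decreasing function $\lambda\geq r$ with the following property. If $W_1,W_2$ are in the family and $x\in W_1$ satisfies $d(x,W_2)\geq D$, then there is a ray from $x$ in the grid of $W_1$ whose points $y$ satisfy $d(y,W_2)>\lambda(d(x,y))$.
\end{cor}
\begin{proof}
We may assume $W_1=H$. Let $P$ be the component of $x$ in the part of the grid where the inequality holds. If $P$ is finite, regard it as a set of squares. Every edge of $\partial P$ is within distance $3$ of a vertex at which the inequality fails. After adjusting $\lambda$ accordingly, this contradicts Lemma \ref{lem:polygon} with $k=2$, $z_1=\partial P$ and $z_2=0$.
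\end{proof}

We call such a ray a \emph{corridor}. Taking $r$ large, we may assume that a corridor stays in one half-space of $W_2$. This has two consequences for a uniform family. First, parallel walls are at uniformly bounded Hausdorff distance. Second, $W_1$ crosses $W_2$ as soon as it has a $D$-deep point in each half-space of $W_2$. We call two such points \emph{witnesses} of the crossing.

We also need an elementary fact about the plane.

\begin{lem}\label{lem:planar}
Let $P\subseteq H$, regarded as a set of squares. Suppose $x$ and $y$ are the initial points of rays contained in $P$ and $H\setminus P$ respectively. Then $\partial P$ contains a ray that starts within $d_H(x,y)+2$ of $x$.
\end{lem}
\begin{proof}
A shortest path of squares from $x$ to $y$ crosses $\partial P$ an odd number of times. A finite component of $\partial P$ is a cycle enclosing neither $x$ nor $y$, so it is crossed an even number of times. Hence the path crosses an infinite component.
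\end{proof}

\section{Inseparable Sets}\label{sec:insep}

\begin{defn}
A set $Z\subseteq\Gamma$ is \emph{inseparable} if for every $C$ there is a $D$ such that, for every $C$-cut $U$, the set $Z$ does not contain both a $D$-deep point of $U$ and a $D$-deep point of $U^c$.
\end{defn}

The images of $Z$ under a uniform family of quasi-isometries are inseparable, with a common choice of $D$. The aim of this section is the following.

\begin{prop}\label{prop:insep}
The wall $H$ is two-sided and coarsely contains an infinite inseparable set.
\end{prop}

\subsection{Two Criteria}

\begin{lem}\label{lem:commens}
Let $N\leq S\leq\Gamma$, where $N$ is finitely generated and amenable, $S$ is non-amenable, and $S$ commensurates $N$. Then $N$ is inseparable.
\end{lem}
\begin{proof}
We may assume $S$ is finitely generated. Let $(s_n)$ be the simple random walk on $S$. Since $N$ is amenable, $\ell^2(S/N)$ is weakly contained in $\ell^2(S)$. So there is a $\rho<1$ with $\mathbb P(z\in s_nN)\leq\rho^n$ for all $z$.

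Suppose $x,y\in N$ are $D$-deep in a $C$-cut $U$ and in $U^c$ respectively. Join them by a path in the Cayley graph of $N$. The cosets $s_nN$ and $s_{n+1}N$ are at bounded Hausdorff distance. At each step, move every vertex of the path to a closest point of the next coset, and interpolate by bounded paths in that coset. This gives a path in $s_nN$ from $x_n$ to $y_n$ that lies within distance $O(n+1)$ of $x$.

The processes $(x_n)$ and $(y_n)$ have steps bounded independently of $x$ and $y$, and take any given value with probability at most $\rho^n$. As in Lemma \ref{lem:trap}, if $D$ is large in terms of $C$, then with probability at least $1/2$ we have $x_n\in U$ and $y_n\notin U$ for all $n$. In that event, $s_nN$ contains a point that is near $\bd U$ and within $O(n+1)$ of $x$. The probability of this is $O(n^\nu\rho^n)$, a contradiction for large $n$.
\end{proof}

In the second criterion, quasi-isometries take the place of group elements.

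\begin{lem}\label{lem:pingpong}
Let $B\subseteq G$ be an intersection of at most two half-spaces. Let $h\in H$, and let $\kappa$ be a quasi-isometry of $G$, such that
$$hB\leq B\qquad\text{and}\qquad\kappa B\leq B\setminus hB.$$
Then there is a $D$ with the following property. Suppose any two points of $Z$ are joined by a $D$-deep path in $B$, and each $x\in Z$ is joined to $hx$ and to $\kappa x$ by such paths of length at most some fixed $\ell$. Then $Z$ is inseparable.
\end{lem}
\begin{proof}
Put $q=\nu+2$. For $w=(j_1,\dots,j_q)\in\Z_{\geq0}^q$, let $\psi_w=h^{j_1}\kappa\cdots h^{j_q}\kappa$. Since $h$ is an isometry, these maps and their initial subwords form a uniform family. Each of them takes $B$ to a cut that is $\leq B$. The cuts $\psi_wB$ have pairwise shallow intersections, because $h^j\kappa B\leq h^jB\setminus h^{j+1}B$. Choose, in order:
\begin{itemize}
\item an integer $K\geq2$ such that these maps are $K$-Lipschitz and the preimage of a $C$-cut is a $KC$-cut;
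\item $D_1$ such that no point is $D_1$-deep in two of the $\psi_wB$, using Lemma \ref{lem:trap};
\item $D_2$ such that $\psi_w$ takes $D_2$-deep points of $B$ to $(D_1+K)$-deep points of $\psi_wB$;
\item $D$ such that all initial subwords take $D$-deep points of $B$ to $(D_2+K)$-deep points of $B$, using Lemma \ref{lem:sides}(4).
\end{itemize}
Put $c=qK\ell$. For $x\in Z$, let $\Theta_\Lambda(x)$ be the set of points joined to $x$ by a $D_2$-deep path in $B$ of length at most $c\Lambda$. Concatenating images of the two given paths from $x$ shows that $\psi_w(x)\in\Theta_\Lambda(x)$ for all $w\in[0,\Lambda)^q$.

Given $C$, choose an integer $\Lambda_0>2C(3cK^2)^\nu$ and put $\Lambda_i=K^i\Lambda_0$. Suppose $x,y\in Z$ are $c\Lambda_0$-deep in a $C$-cut $U_0$ and in $U_0^c$ respectively. We construct $K^iC$-cuts $U_i$ with
$$\Theta_{\Lambda_i}(x)\subseteq U_i\qquad\text{and}\qquad\Theta_{\Lambda_i}(y)\subseteq U_i^c.$$
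This is a contradiction, since $y\in\Theta_{\Lambda_i}(x)$ for large $i$.

Given $U_i$ and $w\in[0,\Lambda_i)^q$, the cut $\psi_w^{-1}(U_i)$ contains $x$ and not $y$. If it does not contain all of $\Theta_{\Lambda_{i+1}}(x)$, then some point of $\bd U_i$ is $D_1$-deep in $\psi_wB$ and lies within $3cK^2\Lambda_i$ of $x$. Different $w$ give different points. So the number of such $w$ is at most
$$K^iC(3cK^2\Lambda_i)^\nu\leq C(3cK^2)^\nu\Lambda_i^{\nu+1}<\tfrac12\Lambda_i^q.$$
The same bound holds for $y$. Hence we can take $U_{i+1}=\psi_w^{-1}(U_i)$ for some $w$.
\end{proof}

\subsection{Recurrent Seams}
A \emph{seam} is a pair $(W',\gamma)$, where $W'=\phi(H)$ is a wall in $G$ and $\gamma$ is a ray or line in $H$ with $\gamma\preceq W'$. Choose $\gamma'(i)\in H$ such that $\phi(\gamma'(i))$ is at bounded distance from $\gamma(i)$. The \emph{view from $i$} consists of the chart $\gamma(i)^{-1}\phi\,\gamma'(i)$, with its coarse inverse, and the two sequences $\gamma(i)^{-1}\gamma(i+\cdot)$ and $\gamma'(i)^{-1}\gamma'(i+\cdot)$.

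The pointwise limits of views as $i\to\infty$ form a compact space of seams, on which the shift acts continuously. Take a minimal closed invariant subset. For each $n$, the set $\{j\mid\gamma(j)\in N_n(1)\}$ has bounded size and varies lower semicontinuously, so it is locally constant on a dense open subset. By Baire's theorem, there is a seam at which it is locally constant for every $n$. We call this seam \emph{recurrent}, and a \emph{recurrent limit} of the original one.

For a recurrent seam and a given $n$, call $i$ a \emph{return time} if the views from $i$ and $0$ agree on $N_n(1)$, including the parametrised intersection of the whole line with this ball. By minimality, return times occur with bounded gaps. We always take $n$ large enough to cover the finite pattern under discussion. Since $\gamma$ is simple, the following holds.
\begin{itemize}
\item[$(**)$] For every $\Delta$ there is an $\epsilon>0$ such that, for all large $R$, there are at least $\epsilon R$ return times $i\in[0,R]$ with the points $\gamma(i)$ pairwise at distance at least $\Delta$.
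\end{itemize}
From now on, $h$ denotes an element of $H$ and $h'$ a translation of $W'$. The walls $hW'$ and $h'H$ coarsely contain $\gamma$. Since $H$ is abelian, the view from $i$ determines their translates by $\gamma(i)^{-1}$. So finite patterns formed by these walls also reappear at return times.

\begin{lem}\label{lem:select}
There is a recurrent seam $(W',\gamma)$ such that either:
\begin{enumerate}
\item[(A)] $W'$ crosses $H$; or
\item[(B)] no two of the walls $hW'$ and $h'H$ cross, and $W'$ satisfies the hypotheses of Lemma \ref{lem:asymp}.
\end{enumerate}
\end{lem}
\begin{proof}
Start with a wall $W'$ that crosses $H$. Let $I$ and $O$ be the sets of points of $H$ that are $D$-deep in its two half-spaces, where $D$ is large enough for witnesses. By Corollary \ref{cor:corridor}, each of them contains a ray. The rest of $H$ lies in some $N_r(W')$; let $m$ be given by Lemma \ref{lem:asymp} for this $r$. The set
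$$P=\{x\in H\mid d_H(x,I)\leq\min(m,d_H(x,O))\}$$
contains $I$ and misses $O$. By Lemma \ref{lem:planar}, $\partial P$ contains a ray $\gamma$. Every point of $\gamma$ is at bounded distance from $I$. It is also at bounded distance either from $O$ or from an $m$-ball of $H$ contained in $N_r(W')$. In particular, $(W',\gamma)$ is a seam.

These properties pass to a recurrent limit. In the limit, $W'$ is not parallel to $H$, by Corollary \ref{cor:corridor}. So if (A) and (B) both fail, two of the walls $hW'$ and $h'H$ cross. By recurrence, they have witnesses of any prescribed depth at bounded distance from every point of $\gamma$. Apply a quasi-isometry taking one of these walls to $H$, and choose a ray in $H$ near the image of $\gamma$. A recurrent limit of this new seam still has witnesses, so it satisfies (A).
\end{proof}

The next two lemmas use the fact that $H$ has rank two. In both, linearly many rays have to leave a square whose perimeter is also linear.

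\begin{lem}\label{lem:jordan}
In case (A), let $E_1,E_2$ be disjoint sides of $W'$. If $p_1,p_2\in H$ are sufficiently deep in $E_1,E_2$ respectively, they lie in different components of $\R^2\setminus\gamma$. In particular, $H$ is two-sided.
\end{lem}
\begin{proof}
We may assume that $E_j=\phi E_j^0$, where both $E_j^0$ are invariant under a finite index subgroup $H_1\leq H$. Suppose $p_1$ and $p_2$ lie in the same component. Then there is a finite polygonal tree $\Upsilon\subseteq\R^2$ that contains $p_1$ and $p_2$ and meets $\gamma$ in a single leaf. At return times, the translates $\Upsilon_i=\gamma(i)\Upsilon$ meet $\gamma$ in the same way.

Take $\Delta$ large. By $(**)$, after decreasing $\epsilon$, there are $M\geq\epsilon R$ return times in $[0,R]$ for which the $\gamma(i)$ are $\Delta$-separated and the $\gamma'(i)$ lie in one coset $aH_1$. For these times, $\gamma(i)p_j$ is deep in $E_j':=\phi aE_j^0$. Take a corridor from each point $\gamma(i)p_j$. If the $p_j$ are deep enough, it misses $\gamma$ and stays in $E_j'$. All the trees lie in a fixed neighbourhood of $W'$, so if $\Delta$ is large, it misses every tree other than $\Upsilon_i$. Keep the part after its last point in $\Upsilon_i$, up to the first subsequent point on the boundary of $[-2R,2R]^2$.

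The distance from these endpoints to $W'$ tends to infinity with $R$. Divide the boundary of the square into $o(R)$ arcs that are short compared with this distance. The union of the corridors and the arcs they meet has $o(R)$ components. Each component misses $\gamma$ and lies in $E_1'$ or $E_2'$.

Form a bipartite graph. One class of vertices consists of the sets $\Upsilon_i\setminus\gamma$. The other consists of these components together with $\gamma$. Join two vertices when the corresponding sets touch. This graph is simple and planar, and each of the $M$ vertices in the first class has degree at least three. Euler's formula gives $3M\leq2(M+o(R))$, which is false for large $R$.

Every side of $W'$ divides $H$, and $\R^2\setminus\gamma$ has two components. So $W'$ cannot have three disjoint sides.
\end{proof}

\begin{lem}\label{lem:noncross}
In case (A), let $A'$ be a half-space of $W'$. There is a $D$ with the following property. Suppose $p\in H$ is $D$-deep in $A'\setminus hA'$. Let $W^*$ be either $W'$, or a wall $h'H$ with $d(p,h'H)\geq D$. Then $W^*$ does not cross $hW'$.
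\end{lem}
\begin{proof}
The walls involved lie in a uniform family independent of $h$ and $h'$. Suppose $W^*$ crosses $hW'$. Apply Lemma \ref{lem:planar} in the grid of $W^*$, to the points that lie in $hA'$ and to corridors from two witnesses. This gives a ray in $W^*$ within a uniform distance of $hW'$. By recurrence, such a ray $\beta_i$ starts at bounded distance from $\gamma(i)$ for each return time $i$.

By Lemma \ref{lem:jordan}, a path of squares $\eta$ from $h^{-1}p$ to $p$ crosses $\gamma$ an odd number of times. We include $\eta$ in the pattern that defines return times.

Take $\Delta$ large, list the return times given by $(**)$ in increasing order, and mark every second one. For each marked $i$, follow $\beta_i$ to the boundary of a square of side $O(R)$ in the grid of $W^*$. We choose this square to surround the initial points, with boundary at distance at least $R$ from $\gamma[0,R]$. By the pigeonhole principle, there are marked times $i<j$ whose endpoints are at a distance bounded independently of $R$. Join these endpoints to obtain a path $\beta$ from near $\gamma(i)$ to near $\gamma(j)$. Let $m$ be an unmarked time in our list between $i$ and $j$, and put $x=\gamma(m)p$.

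We apply Lemma \ref{lem:polygon} to the following walls and paths:
\begin{align*}
H,\ W',\ hW',\ H&\quad\text{and}\quad \gamma[i,j],\ \beta,\ h\gamma[i,j]&&\text{if }W^*=W';\\
H,\ W',\ h'H,\ hW',\ H&\quad\text{and}\quad \gamma[i,j],\ h'\gamma[i,j],\ \beta,\ h\gamma[i,j]&&\text{if }W^*=h'H.
\end{align*}
Complete each path by segments of bounded length so that it runs from $\gamma(i)$ to $\gamma(j)$, staying in the grid for the last one. Apart from these segments and the join in $\beta$, each path is within a uniform distance $r$ of its two walls. This $r$ determines $\lambda$ and $D$. The added segments are far from $x$ if $\Delta$ is large, and the join is far from $x$ if $R$ is then taken large. So the paths lie in the required sets $Y_{k-1}\cap Y_k$.

The first and last paths bound the $2$-chain $P$ swept out by $\gamma[i,j]$ as it is translated by $h$. The coefficient of $x$ in $P$ is the parity of the number of times $\gamma(m)\eta$ crosses $\gamma[i,j]$. As $m$ is a return time and $\Delta$ is large, this is odd. This contradicts Lemma \ref{lem:polygon}.
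\end{proof}

\subsection{Existence of an Inseparable Set}

\begin{proof}[Proof of Proposition \ref{prop:insep}]
Take the seam given by Lemma \ref{lem:select}. The wall $H$ is two-sided, by Lemma \ref{lem:jordan} in case (A) and by Lemma \ref{lem:asymp} in case (B). In each case we verify the hypotheses of Lemma \ref{lem:pingpong}.

\emph{Case (A).} Since $A'$ divides $H$, there are $p,h\in H$ with $p$ very deep in $A'\setminus hA'$. This corner is deep by Lemma \ref{lem:trap}. The corners $A'\cap hA'$ and $A'^c\cap hA'^c$ are deep because $A'$ divides $H$ and $h$ moves $H$ a bounded distance. Lemma \ref{lem:noncross} now gives $hA'\leq A'$.

Fix a point $p'$ very deep in $hA'$. Since $A$ divides $W'$, there are translations $h_1',h_2'$ of $W'$ such that $p$ and $p'$ are very deep in both $h_1'A^c$ and $h_2'A$. By Lemma \ref{lem:noncross}, some corner of $hA'$ and $h_1'A$ is shallow. The corners containing $p$ and $p'$ are deep. So is $h_1'A\setminus hA'$, since it is $\geq h_1'(A\setminus A')$. Hence $hA'\leq h_1'A^c$. In the same way, $hA'\leq h_2'A$.

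Put $B=A'$ and $\kappa=h_1'\bar h_2'h$, where $\bar h_2'$ is the inverse translation. Translations of $W'$ preserve $A'$ up to equivalence, so $\kappa B\leq B$. Also $\kappa B\leq h_1'A\leq(hB)^c$. Let $Z=\{\gamma(i)p''\}$, where $p''\in H$ is sufficiently deep in $A'$ and $i$ ranges over the return times. Both $h$ and $\kappa$ move $Z$ a bounded distance, since $Z\preceq H$ and $Z\preceq W'$. Parts (3) and (4) of Lemma \ref{lem:sides} provide the required paths.

\emph{Case (B).} Let $A'<A$ and $\chi$ be as in Lemma \ref{lem:asymp}. By part (2), that lemma also applies with the two walls exchanged. So there is a translation $h'$ of $W'$ with $h'A<A$. Take a point very deep in $A\setminus h'A$. By part (2) again, it is very deep in $hA'$ for some $h$ with $\chi(h)<0$. Both $hA'$ and $h'A$ lie between $A'$ and $A$, so they are comparable, and therefore $h'A\leq hA'$. Put $B=A\setminus A'$ and $\kappa=h'$. Up to equivalence,
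$$hB=A\setminus hA'\leq B\qquad\text{and}\qquad\kappa B=h'A\setminus A'\leq B\setminus hB.$$

Scale $\chi$ so that the strip $\{-1<\chi<0\}$ is infinite and coarsely connected. The wall $H$ has points arbitrarily deep in $A'^c$, since $H\not\preceq W'$ and $A'\leq A$. Choose $g$ very deep in $A$, and then $p\in H$ much deeper in $A'^c$. Let
$$Z=\{xpg\mid x\in H,\ -1<\chi(x)<0\}.$$
When $\chi(x)<0$, the point $xp$ is very deep in $xA'^c\leq A'^c$. So Lemma \ref{lem:sides}(3) joins nearby points of $Z$ to one another, and each $z\in Z$ to $hz$, by bounded $D$-deep paths in $B$.

It remains to join $z$ to $h'z$. By Lemma \ref{lem:sides}(3), for large $D_1$ there is an $\ell_1$ such that every point $z'$ at distance $D_1$ from $A'$ is joined to $h'z'$ by a $D$-deep path in $A'^c$ of length at most $\ell_1$. Take $D_2$ much larger than $D+\ell_1$. The set $Z$ lies near the half-plane $\{\chi>0\}$. So if $g$ was chosen deep enough, $z$ is joined to a point of $A'$ by a $D_2$-deep path in $A$ of bounded length. Let $\beta$ be the part of this path up to its first point $z'$ at distance $D_1$ from $A'$. Follow $\beta$, then the path from $z'$ to $h'z'$, and then $h'\beta$ backwards. The first two pieces are $D$-deep in $B$. So is the third when $D_1$ and $D_2$ are large, by $h'B\leq B$ and Lemma \ref{lem:sides}(4).
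\end{proof}

\section{Crossed Walls}\label{sec:crossed}

Say that two walls are \emph{linked} if they are joined by a finite sequence of walls in which consecutive terms cross. Every wall is crossed by some wall, and parallel walls cross the same walls, so parallel walls are linked. Quasi-isometries therefore permute the linking classes. Let $\cW$ be the class of $H$ and let $S\leq G$ be its stabiliser. Fix a quasi-isometry $f:G\to\Gamma$ with $f(1)=1$, and let $S'\leq\Gamma$ be the stabiliser of $f\cW$.

\subsection{The Fibre}

\begin{lem}\label{lem:stab}
The union of the walls of $\cW$ in any uniform family is coarsely contained in $S$. The same holds for $f\cW$ and $S'$. In particular, $f(S)$ is parallel to $S'$.
\end{lem}
\begin{proof}
Apply charts to a fixed wall crossing $H$. This shows that for each wall $W$ in the family and each $x\in W$, some wall from a second uniform family has witnesses for $W$ within a uniform distance of $x$. These are also witnesses for any wall in the family whose half-space agrees with that of $W$ on a large ball about $x$. So the linking class of $x^{-1}W$ is determined by the intersection of its half-space with a fixed ball about $1$. Hence $x^{-1}\cW$ takes finitely many values as $W$ ranges over the walls of $\cW$ in the family and $x$ ranges over $W$. The points $x$ thus lie in finitely many right cosets of $S$. The proof in $\Gamma$ is the same.

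For the last assertion, apply this to the walls $f(sH)$ with $s\in S$, and to the walls $\bar f(s'f(H))$ with $s'\in S'$.
\end{proof}

By Lemma \ref{lem:nonamen}, $S$ is non-amenable and contains a hyperbolic element $t$ whose axis contains $e$. The group $S'$ is coarsely equivalent to $S$, so it is also non-amenable.

\begin{lem}\label{lem:fibre}
There is an epimorphism $\chi:H\to\Z$ whose kernel $L$ is commensurated by $S$ and is inseparable. Moreover, $N_r(H)\cap N_r(tH)\preceq L$ for every $r$.
\end{lem}
\begin{proof}
Let $Z$ be given by Proposition \ref{prop:insep}. We claim that $Z\preceq W$ for every $W\in\cW$. Suppose $Z\preceq W_1$, and $W_2$ crosses $W_1$ and has half-space $A_2$. There are translations $h_+$ and $h_-$ of $W_1$ taking a given point of $Z$ very deep into $A_2$ and $A_2^c$ respectively. By inseparability, $h_+Z\preceq A_2$ and $h_-Z\preceq A_2^c$. Both sets $h_\pm Z$ are parallel to $Z$, so $Z\preceq W_2$. The claim follows by induction.

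The wall $tH$ is not parallel to $H$. Otherwise all the walls $t^kH$ would be parallel to $H$, and hence uniformly close to it by Corollary \ref{cor:corridor}. As $Z\preceq H\cap tHt^{-1}$, this subgroup is infinite cyclic. Let $L$ be the maximal cyclic subgroup of $H$ containing it. For $s\in S$ we have $Z\preceq sH$ and $Z\preceq stH$, so $Z\preceq sL$. Thus $L\cap sLs^{-1}$ is infinite. Finally, $L$ is inseparable by Lemma \ref{lem:commens}.
\end{proof}

\begin{lem}\label{lem:product}
Fix a uniform family.
\begin{enumerate}
\item For every $r$ there is an $r'$ such that if $W\in\cW$ is in the family and $s\in S\cap N_r(W)$, then $sL\subseteq N_{r'}(W)$.
\item If $\theta$ is a quasi-isometry of $G$ preserving $\cW$, then the Hausdorff distance from $\theta(L)$ to $L$ is bounded in terms of the constants of $\theta$ and $d(1,\theta(1))$.
\item Suppose $W'$ is in the family and crosses $H$, with witnesses in $H\cap N_r(x)$, where $x\in H$. Then $W'$ has a half-space $A'$ such that $y\in H$ becomes arbitrarily deep in $A'$ as $\chi(y)-\chi(x)\to+\infty$, and in $A'^c$ as $\chi(y)-\chi(x)\to-\infty$. The rate depends only on $r$ and the family.
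\end{enumerate}
\end{lem}
\begin{proof}
(1) As in the proof of Lemma \ref{lem:stab}, a wall of $\cW$ from a second uniform family has very deep points in both half-spaces of $W$, at bounded distance from $s$. By Lemma \ref{lem:stab}, there are such points $s_+,s_-$ in $S$. The cosets $s_\pm L$ are inseparable, so each lies in a bounded neighbourhood of the corresponding half-space. Both are at bounded Hausdorff distance from $sL$, because $S$ commensurates $L$. Hence $sL$ lies near $W$.

(2) By (1), $L$ lies in bounded neighbourhoods of the walls $\bar\theta(H)$ and $\bar\theta(tH)$. So $\theta(L)$ lies near $H$ and $tH$, and therefore near $L$. The same applies to $\bar\theta$.

(3) By (1), if one point of a coset $yL\subseteq H$ is far from $W'$, then the whole coset is far from $W'$, uniformly. Also, the distance to $W'$ is bounded on each coset. So $\chi$ tends to $+\infty$ or $-\infty$ along a corridor from a witness. This corridor meets every coset beyond the witness in that direction. These cosets therefore become deep in the half-space of the witness, at a uniform rate. The corridor from the other witness must go in the opposite direction.
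\end{proof}

\begin{lem}\label{lem:fibregamma}
The set $Y=f(L)$ is parallel to an infinite cyclic subgroup $L'\leq S'$ that is commensurated by $S'$.
\end{lem}
\begin{proof}
Let $l$ generate $L$, and choose $y_i\in S'$ at bounded distance from $f(l^i)$. Apply Lemma \ref{lem:product}(2) to $\bar fy_i^{-1}fl^i$. It shows that left multiplication by $y_i^{\pm1}$ preserves $Y$ up to uniformly bounded error, and so induces a quasi-isometry of $L\cong\Z$ with uniform constants. This quasi-isometry moves $0$ a distance $O(|i|+1)$. It follows that the sets $F_R=\{y_i^{\pm1}\mid |i|\leq R\}$ satisfy $|F_R^3|=O(R)=O(|F_R|)$. By the theorem of Breuillard, Green and Tao \cite[Remark 1.5 and Theorem 1.6]{BrGT}, there is an $M$ such that each $F_R$ is covered by $M$ left cosets of a virtually nilpotent subgroup $N^{(R)}$.

Colour $[-R,R]$ according to the coset containing $y_i$, and pass to a limiting colouring of $\Z$. By Brown's lemma \cite{Bro}, there is an $m$ such that one colour contains arbitrarily long increasing sequences with gaps at most $m$. There are finitely many elements $y_i^{-1}y_j$ with $|i-j|\leq m$ and $i,j$ of the same colour. They all lie in one $N^{(R)}$, so they generate a virtually nilpotent group $N\leq S'$. Translating the middle point of a long sequence to the identity shows that longer and longer segments of $Y$ about $1$ lie within a fixed distance of $N$. Thus $Y\preceq N$.

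Among finitely generated virtually nilpotent subgroups of $S'$ that coarsely contain $Y$, choose $N$ of least Hirsch length. For $s\in S'$, the set $sY$ is parallel to $Y$ by Lemma \ref{lem:product}(2), so $Y\preceq N\cap sNs^{-1}$. By minimality, $S'$ commensurates $N$. Hence $N$ is inseparable by Lemma \ref{lem:commens}. The proof of Lemma \ref{lem:product}(1) now shows that $N\preceq W$ for every $W\in f\cW$. Taking $W=f(H)$ and $W=f(tH)$ gives $N\preceq Y$. So $N$ is two-ended, and we let $L'$ be an infinite cyclic subgroup of finite index.
\end{proof}

\subsection{Closing Up a Wall}

\begin{lem}\label{lem:closing}
Let $A_1$ be a half-space of a wall $W_1\in f\cW$, and suppose $g\in S'$ satisfies $N_1(gA_1)\subseteq A_1$. Then a power of $g$ and a non-trivial element of $L'$ generate a subgroup $J\cong\Z^2$, and there is a set $U$ with $\bd U\preceq J$ that divides $W_1$. In particular, $J$ coarsely separates $\Gamma$.
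\end{lem}
\begin{proof}
We have $N_k(g^kA_1)\subseteq A_1$ for $k\geq0$, so the distance between $W_1$ and $g^kW_1$ tends to infinity with $|k|$. Since $L'\preceq W_1$, the group $L'=\langle l'\rangle$ has polynomial growth in $\Gamma$. There is a relation $g^{-1}l'^ag=l'^b$ with $a,b\neq0$. We must have $|a|=|b|$, for otherwise $L'$ would be exponentially distorted. So after passing to powers, $g$ and $l'$ commute. They generate a subgroup $J\cong\Z^2$, and $W_1\cap N_r(J)\preceq L'$ for every $r$.

We now use arbitrary $1$-cochains on the Cayley graph of $\Gamma$. Call a cochain \emph{small} if its support is coarsely contained in $L'$. Each wall $W\in f\cW$ has two halves, the images of $\{\chi\geq0\}$ and $\{\chi<0\}$ under its chart. Split the coboundary of the indicator function of a half-space accordingly, as $c_W^++c_W^-$. If $W$ and $W'$ cross, parts (2) and (3) of Lemma \ref{lem:product} show that, modulo small cochains, the coboundaries of the four corners are the four sums $c_W^\pm+c_{W'}^\pm$. Put $c=c^+_{W_1}$. Adding such relations along a sequence of walls linking $W_1$ to $gW_1$, we find a small cochain $b$ such that $c+gc+b$ is a coboundary.

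The supports of $g^kc$ and $g^kb$ leave every finite set as $|k|\to\infty$, and a pointwise limit of coboundaries is a coboundary. So there are sets $U^+$ and $U^-$ with
$$\delta1_{U^+}=c+\sum_{k\geq0}g^kb\qquad\text{and}\qquad\delta1_{U^-}=c+\sum_{k<0}g^kb.$$
Put $U=U^+\triangle U^-$, so that $\bd U\preceq J$. We have $\bd U^+\preceq A_1$ and $\bd U^-\preceq A_1^c$. Since walls are two-sided, Lemma \ref{lem:sides}(3) shows that $1_{U^+}$ is constant on the very deep points of $A_1^c$, and $1_{U^-}$ is constant on the very deep points of $A_1$.

Choose a point far from $J$ in each half of $W_1$. Near each, take a path of bounded length from a very deep point of $A_1^c$ to a very deep point of $A_1$. The cochain $c$ has value $1$ on the path in the positive half and $0$ on the other. So $1_{U^+}$, and therefore $1_U$, takes different values at the two endpoints in $A_1$. Hence $U$ divides $W_1$.
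\end{proof}

\begin{lem}\label{lem:skewer}
There exist $A_1$ and $g$ as in Lemma \ref{lem:closing}.
\end{lem}
\begin{proof}
Let $W'$ cross $H$, with half-space $A'$ as in Lemma \ref{lem:product}(3), and take $a\in H$ with $\chi(a)=1$. Fix a large $R$. By the pigeonhole principle, there are $i<j$, with $j-i$ arbitrarily large, such that $g=f(a^j)f(a^i)^{-1}$ takes $A_1:=fa^iA'$ to a half-space agreeing with $fa^jA'$ on $N_R(f(a^j))$.

In $G$, consider the walls $V_1=a^iW'$ and $V_2=\bar fgf(V_1)$. They lie in a uniform family. If $R$ is large, they cross $H$, with witnesses at uniformly bounded distance from $a^i$ and $a^j$ respectively. In particular, $g\in S'$. Moreover, the half-spaces corresponding to $A_1$ and $gA_1$ are the ones given by Lemma \ref{lem:product}(3).

We claim that the distance between $V_1$ and $V_2$ tends to infinity with $j-i$. Suppose it is at most $r$. By Lemmas \ref{lem:stab} and \ref{lem:product}(1), there is a coset $sL$ with $s\in S$ that lies near both $V_1$ and $V_2$. Similarly, $a^iL$ lies near $V_1$ and $a^jL$ lies near $V_2$. All these bounds are independent of $i$ and $j$. By Lemma \ref{lem:product}(3), the point $x=a^{\lfloor(i+j)/2\rfloor}$ is far from $V_1$ and $V_2$. The three cosets are parallel. Take very long corresponding segments of $a^iL$, $sL$ and $a^jL$, and complete them by paths of bounded length to have common endpoints. The first and third then bound a region of $H$ that contains $x$. This contradicts Lemma \ref{lem:polygon} for the walls $H,V_1,V_2,H$.

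So for $j-i$ large, the walls of $A_1$ and $gA_1$ are far apart. The second passes near $f(a^j)$, so it lies deep in $A_1$. The first passes near $f(a^i)$, so it lies deep in $gA_1^c$. Thus $gA_1\setminus A_1$ has empty boundary and is empty. Hence $N_1(gA_1)\subseteq A_1$.
\end{proof}

\section{Constructing a Splitting}\label{sec:final}

\subsection{Uncrossed Walls}
\emph{In this subsection, we assume that no wall crosses $H$.} Then no two walls cross, in $G$ or in $\Gamma$. Call a wall \emph{periodic} if it is parallel to a subgroup. Such a subgroup is coarsely equivalent to $\Z^2$, so it is virtually $\Z^2$.

\begin{lem}\label{lem:atom}
Let $A_*$ be a half-space in $\Gamma$. Then some pointwise limit of translates of $A_*$ is a half-space of a periodic wall.
\end{lem}
\begin{proof}
Let $\Omega$ be the closure of $\Gamma A_*$ in $\{0,1\}^\Gamma$, with $\emptyset$ and $\Gamma$ removed. It is locally compact and consists of half-spaces from one uniform family. The function $n(R)=|\bd A_*\cap N_R(1)|$ grows polynomially, so there are $R_k$ with $n(R_k+k)/n(R_k-k)\to1$. A subsequence of the measures
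$$\frac1{n(R_k)}\sum_{g\in N_{R_k}(1)}\delta_{g^{-1}A_*}$$
converges to a non-zero $\Gamma$-invariant Radon measure $\mu$ on $\Omega$.

Take a half-space in the support of $\mu$, with wall $W_0$. By Lemma \ref{lem:asymp}, the wall of every nearby half-space coarsely contains a half-plane of $W_0$, and hence one of its four quadrants. So for some quadrant $\Pi$ and some $r$, the set
$$\mathcal E=\{A'\in\Omega\mid\Pi\subseteq N_r(\bd A')\}$$
has positive measure. Choose $x_k\in\Pi$, further and further from the edges of $\Pi$, such that $x_k^{-1}W_0$ converges to a wall $W_\infty$. The sets $x_k^{-1}\mathcal E$ have equal measure and lie in one compact set. So the half-spaces that belong to infinitely many of them form a set of positive measure. By Lemma \ref{lem:sides}(2), each of these half-spaces is a side of $W_\infty$. By Lemma \ref{lem:sides}(1), a single equivalence class $[A']\subseteq\Omega$ has positive measure.

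By Lemma \ref{lem:sides}(4), equivalent members of $\Omega$ have boundaries at uniformly bounded Hausdorff distance. So the classes $x^{-1}[A']$ with $x\in\bd A'$ lie in one compact set. They have equal positive measure and are pairwise equal or disjoint, so there are finitely many of them. Hence $\bd A'$ is parallel to the stabiliser of $[A']$.
\end{proof}

\begin{prop}\label{prop:periodic}
Every wall in $\Gamma$ is periodic.
\end{prop}
\begin{proof}
Suppose $W$, with half-space $A_*$, is not periodic. By Lemma \ref{lem:atom}, some periodic wall $W_1$ has a half-space agreeing with $A_*$ on a very large ball centred on $W$. Apply Lemma \ref{lem:asymp} in the charts of both walls. We find that walls are two-sided, that $W_1$ coarsely contains a half-plane $\Pi_1$ of $W$, and that $h_1A_*<A_*$ for some translation $h_1$ of $W_1$. Since $h_1$ moves $\Pi_1$ a bounded distance, $\Pi_1\preceq h_1W$.

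Now apply Lemma \ref{lem:atom} to a limit of half-spaces $x_k^{-1}A_*$, where $x_k\in W$ and $d(x_k,W_1)\to\infty$. We obtain $W_2$, $\Pi_2$ and $h_2$ with the same properties, where $W_2$ contains a point as far from $W_1$ as we like. By two-sidedness and Lemma \ref{lem:sides}(4), parallel walls in a uniform family are uniformly close. So we may assume that $W_2$ is not parallel to $W_1$. The corresponding subgroups then have virtually cyclic intersection, so $\Pi_1\cap\Pi_2$ contains no sector. Thus $\Pi_1$ and $\Pi_2$ are opposite half-planes, and $W\preceq\Pi_1\cup\Pi_2$.

By Lemma \ref{lem:asymp}(2), each $h_iA_*$ agrees with $A_*$, outside a fixed neighbourhood of $W$, on arbitrarily large balls centred on $W$. So $h_1A_*\cap hh_2A_*$ is deep for some translation $h$ of $W$. These two half-spaces are both $<A_*$, so they are comparable. The larger lies between the smaller and $A_*$. Its wall therefore coarsely contains both $\Pi_1$ and $\Pi_2$, and is parallel to $W$. By two-sidedness, it is equivalent to $A_*$. This is a contradiction.
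\end{proof}

\subsection{The Main Theorem}

\begin{thm}\label{thm:main}
Let $G$ be a group of type $FP_3^{\Z_2}$ that is not virtually polycyclic. Suppose $G$ splits over a virtually $\Z^2$ subgroup $H_0$ of polynomial growth in $G$, and no infinite index subgroup of $H_0$ coarsely separates $G$. Then one of the following holds.
\begin{enumerate}
\item For every quasi-isometry $f:G\to\Gamma$, the set $f(H_0)$ is at finite Hausdorff distance from a subgroup over which $\Gamma$ splits.
\item Some element $l\in H_0$ and some element acting hyperbolically on the Bass--Serre tree generate a subgroup $J\cong\Z^2$ that crosses $H_0$. For every quasi-isometry $f:G\to\Gamma$, the group $\Gamma$ is coarsely separated by a subgroup isomorphic to $\Z^2$, which contains a cyclic subgroup at finite Hausdorff distance from $f(\langle l\rangle)$.
\end{enumerate}
\end{thm}
\begin{proof}
We may assume $f(1)=1$. Suppose first that some wall crosses $H$. A suitable power $g$ of the element $t$ of Section \ref{sec:crossed} satisfies $N_1(gA)\subseteq A$. Lemma \ref{lem:closing}, applied to the identity map of $G$, gives $J$. For general $f$, Lemmas \ref{lem:fibregamma}, \ref{lem:closing} and \ref{lem:skewer} give the required subgroup of $\Gamma$. So (2) holds.

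Now suppose that no wall crosses $H$. By Proposition \ref{prop:periodic}, $f(H)$ is parallel to a virtually $\Z^2$ subgroup $H'$. By Lemma \ref{lem:sides}(1), no infinite index subgroup of $H'$ coarsely separates $\Gamma$. After passing to a finite index subgroup, we may therefore assume that $H'$ preserves a side $E$ of $f(H)$.

No coset $gH'$ is divided by $E$. A coset that meets both $E$ and $E^c$ passes within a bounded distance of $H'$, and there are finitely many $H'$-orbits of such cosets. So there is an $r$ such that every coset lies in $E\cup N_r(H')$ or in $E^c\cup N_r(H')$. As in \cite{Mar}, put
$$E'=\{g\in\Gamma\mid gH'\subseteq E\cup N_r(H')\}.$$
This set agrees with $E$ outside $N_r(H')$, so it is a proper $H'$-almost invariant set, and $H'E'H'=E'$. Dunwoody and Roller \cite{DR} proved that a finitely generated group containing such a set, for a virtually polycyclic subgroup $H'$, splits over a subgroup commensurable with a subgroup of $H'$. The edge group coarsely separates $\Gamma$, so it is commensurable with $H'$ itself. So (1) holds.
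\end{proof}

\subsection{Applications}\label{sec:apps}
A subgroup $K\leq\Gamma$ has \emph{codimension one} if the quotient of the Cayley graph by $K$ has more than one end. A coarsely separating subgroup contains a subgroup of codimension one, namely the stabiliser of a deep complementary component \cite[Section 5.3]{Mar}. We use the algebraic torus theorem.

\begin{thm}[\cite{DSw}]\label{thm:att}
Suppose a finitely generated group $\Gamma$ has a virtually polycyclic codimension one subgroup of Hirsch length $n\geq1$, and none of smaller Hirsch length. Then $\Gamma$ is virtually polycyclic, or splits over a virtually polycyclic subgroup of Hirsch length $n$, or has a virtually polycyclic normal subgroup of Hirsch length $n-1$ with non-elementary Fuchsian quotient.
\end{thm}

\begin{thm}\label{thm:qi}
Let $G$ be a one-ended finitely presented group of type $FP_3^{\Z_2}$ that is not virtually polycyclic and does not split over a two-ended subgroup. Suppose $G$ splits over a virtually $\Z^2$ subgroup of polynomial growth in $G$. If $\Gamma$ is quasi-isometric to $G$, then either $\Gamma$ splits over a virtually $\Z^2$ subgroup, or $\Gamma$ has a two-ended normal subgroup with Fuchsian quotient.
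\end{thm}
\begin{proof}
Since $G$ contains $\Z^2$, it is not an extension of a finite group by a Fuchsian group. By one-endedness and the case $n=1$ of Theorem \ref{thm:att}, no virtually cyclic subgroup coarsely separates $G$. So Theorem \ref{thm:main} applies, and in both of its cases $\Gamma$ is coarsely separated by a virtually $\Z^2$ subgroup.

The group $\Gamma$ is one-ended, finitely presented and non-amenable. As it contains $\Z^2$, it is not virtually a surface group. By \cite{Pap05}, it does not split over a two-ended subgroup. As for $G$, it follows that $\Gamma$ has no virtually cyclic subgroup of codimension one. It therefore has a virtually $\Z^2$ subgroup of codimension one, and we apply Theorem \ref{thm:att} with $n=2$.
\end{proof}

\begin{cor}\label{cor:semi}
Let $G$ be a one-ended semihyperbolic group, for instance a CAT(0) or biautomatic group, that splits over a virtually $\Z^2$ subgroup but not over a two-ended subgroup. Then every group quasi-isometric to $G$ has a finite index subgroup that splits over a virtually $\Z^2$ subgroup.
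\end{cor}
\begin{proof}
Semihyperbolic groups are finitely presented and of type $FP_\infty$. Their finitely generated abelian subgroups are undistorted, and their polycyclic subgroups are virtually abelian \cite{AB}. If $G$ is virtually polycyclic, it is therefore virtually $\Z^3$, and so is every group quasi-isometric to it. Otherwise Theorem \ref{thm:qi} applies. In its second alternative, the Fuchsian quotient has a finite index subgroup that splits over $\Z$, and we pull this splitting back.
\end{proof}

\end{document}
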